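\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large The functional CLT started at a point under the\\[3pt]
Dedecker--Rio and Kipnis--Varadhan conditions}

\bigskip\bigskip

Abstract
\end{center}

We prove that a centered, square integrable additive functional of a
stationary ergodic Markov chain satisfies the functional central limit theorem
from almost every starting point whenever $X_0\E(S_n|\mathcal F_0)$ is bounded
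in $\LL_1$. A slightly more general criterion contains the main theorem of
Barrera, Peligrad and Peligrad and settles their conjecture on the
Dedecker--Rio condition. Boundedness cannot be relaxed to any rate of growth.
For reversible chains we prove that a finite limiting variance suffices, which
answers a question raised by Kipnis and Varadhan in 1986. As a consequence, the
random walk among stationary ergodic conductances on $\mathbb Z^d$ satisfies
the quenched invariance principle under first moment conditions, in every
dimension.

\section{Introduction and results}

A central limit theorem for a stationary Markov chain is an averaged statement,
because the initial state is drawn from the invariant law. In random media and
in simulation the chain starts from one given state, and one wants the same
limit for almost every such state. This quenched form does not follow from the
averaged one (Voln\'y and Woodroofe, 2014). Barrera, Peligrad and Peligrad
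(2016), cited below as BPP, found a sufficient condition for it. They also put
forward two conjectures: the functional CLT of Dedecker and Rio (2000) is
quenched, and so is that of Kipnis and Varadhan (1986). The second question
goes back to Remark 1.7 of Kipnis and Varadhan. We prove both conjectures, the
first under a weaker hypothesis.

Let $(\xi_n)_{n\ge0}$ be a Markov chain on a measurable space
$(S,\mathcal A)$, with transition kernel $Q$ and invariant probability $\pi$.
We write $\PP^x$, $\E^x$ for the chain started at $x$, $\PP$, $\E$ for the
stationary chain, and $\E_\pi$ for the integral with respect to $\pi$. The
stationary chain is always assumed ergodic. No irreducibility is assumed. Let
$\mathcal F_k=\sigma(\xi_0,\dots,\xi_k)$, and let $\LL_p^0(\pi)$ consist of the
centered functions in $\LL_p(\pi)$. For $f\in\LL_2^0(\pi)$ put
\[
X_i=f(\xi_i),\qquad S_n=S_n(f)=X_1+\dots+X_n,
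\]
\[
v_n=\sum_{j=0}^{n-1}Q^jf,\qquad \theta_n=\frac1n\sum_{k=1}^nv_k,\qquad
f_n=\frac1n\sum_{j=1}^nQ^jf .
\]
Thus $(I-Q)v_n=f-Q^nf$ and $(I-Q)\theta_n=f-f_n$. A general stationary ergodic
sequence fits this setting when its whole past is taken as the state.

We say that the \emph{quenched functional CLT} holds if there is
$\sigma\in[0,\infty)$ such that, for $\pi$-almost every $x$,
\begin{equation}
n^{-1/2}S_{[nt]}\Rightarrow\sigma W(t)\quad\text{under }\PP^x. \label{QF}
\end{equation}
Here $W$ is a standard Brownian motion and $\Rightarrow$ is weak convergence in
the Skorohod space. The \emph{quenched CLT} is the same assertion for $t=1$
only. By a \emph{stationary martingale} we mean
$M_n=M_n(D)=\sum_{i=1}^nD(\xi_{i-1},\xi_i)$, where $D(\xi_0,\xi_1)$ is square
integrable and $\E(D(\xi_0,\xi_1)|\xi_0)=0$.

For irreducible aperiodic chains the averaged CLT is automatically quenched
(Chen, 1999), and Brown, Rosenthal and Zhou (2026) have characterized it through
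the Poisson equation. For general chains, Cuny and Merlev\`ede (2014) proved
(\ref{QF}) under the condition of Maxwell and Woodroofe (2000),
\begin{equation}
\sum_{n\ge1}n^{-3/2}\|\E(S_n|\mathcal F_0)\|_2<\infty, \label{MW}
\end{equation}
and Dedecker, Merlev\`ede and Peligrad (2014) proved it under
$\sum_j\E_\pi|fQ^jf|<\infty$. Theorem 3 of BPP gives (\ref{QF}) when
\begin{equation}
(f_mg_f)_{m\ge1}\text{ is uniformly integrable, where }g_f=\sup_n|v_n|.
\label{BPP}
\end{equation}
Later, Peligrad (2022) obtained the quenched CLT for totally ergodic chains
with $\sum_nn^{-2}\|\E(S_n|\xi_0,\xi_n)\|_2^2<\infty$. That condition is of a
different kind: it forces $\sigma=0$ if the state records the whole past.
Conjecture 9 of BPP concerns the Dedecker--Rio condition, namely the
convergence of $fv_n$ in $\LL_1(\pi)$.

Our first theorem requires neither convergence nor a supremum inside the
integral.

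\begin{theorem}
\label{T1}Let $f\in\LL_2^0(\pi)$. Assume that for some $\varphi\in\LL_2(\pi)$
the function $\tilde f=f-(I-Q)\varphi$ satisfies
\begin{equation}
\liminf_{n\to\infty}\E_\pi|\tilde f\,\theta_n|<\infty. \label{C}
\end{equation}
Then $\sigma^2=\lim_n\E(S_n^2)/n$ exists and is finite, there is a stationary
martingale such that
\begin{equation}
\frac1n\E^x\max_{k\le n}(S_k-M_k)^2\to0\quad\pi\text{-a.s.}, \label{A2}
\end{equation}
and the quenched functional CLT holds with this $\sigma$.
\end{theorem}

\begin{corollary}
\label{C1}Let $f\in\LL_2^0(\pi)$. Each of the following implies the conclusions
of Theorem \ref{T1}.

(a) $\sup_n\E_\pi|fv_n|<\infty$, or equivalently
$\sup_n\E|X_0\E(S_n|\mathcal F_0)|<\infty$.

(b) For one value of $m\ge1$, $\sup_n\E_\pi|f_mv_n|<\infty$ or
$\sup_n\E_\pi|(Q^mf)v_n|<\infty$.

(c) $f\in\LL_p(\pi)\cap(I-Q)\LL_q(\pi)$, where $2\le p\le\infty$ and
$1/p+1/q=1$.
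\end{corollary}

Part (a) proves Conjecture 9 of BPP and covers the condition of Dedecker,
Merlev\`ede and Peligrad. Part (b) contains Theorem 3 of BPP: in (\ref{BPP}) it
is enough that a single one of the functions $f_mg_f$ be integrable. Part (c)
is their Corollary 7 without reversibility and with $p=\infty$ allowed; see
Giraudo (2015) for limit theorems under related integrability conditions. The
next remark shows that the improvement is strict and that boundedness is the
exact threshold in (a).

\begin{remark}
\label{R}(i) There are an ergodic chain and a bounded
$f\in(I-Q)\LL_1(\pi)$ for which (\ref{MW}), (\ref{BPP}) and the Dedecker--Rio
condition all fail.

(ii) Let $1\le a_n\uparrow\infty$. There are an ergodic chain and a bounded
centered $f$ with $\E_\pi|fv_n|=O(a_n)$, such that the functional CLT holds
under $\PP$ with $\sigma=1$ but the quenched CLT fails.
\end{remark}

We turn to reversible chains, those for which $Q$ is self-adjoint on
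$\LL_2(\pi)$. Let $\nu_f$ be the spectral measure of $f$. Kipnis and Varadhan
proved the functional CLT under $\PP$ when
\begin{equation}
\int_{-1}^1\frac{\nu_f(dt)}{1-t}<\infty, \label{KV}
\end{equation}
which is equivalent to the existence of a finite limit of $\E(S_n^2)/n$.
Derriennic and Lin (2001) obtained quenched results under stronger spectral
assumptions, and observed that the analogue of (\ref{KV}) for normal operators
is not sufficient. The weakest spectral assumption we know of is that of Cuny
and Peligrad (2012), who proved the quenched CLT with the extra factor
$(\log^+|\log(1-t)|)^2$ in the integral. No extra factor is needed.

\begin{theorem}
\label{T2}Let the chain be reversible and let $f\in\LL_2^0(\pi)$ satisfy
(\ref{KV}). Then there is a stationary martingale such that
\begin{equation}
\frac1{\sqrt n}\E^x\max_{k\le n}|S_k-M_k|\to0\quad\pi\text{-a.s.}, \label{A1}
\end{equation}
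and the quenched functional CLT holds with
$\sigma^2=\int\frac{1+t}{1-t}\,\nu_f(dt)$.
\end{theorem}

Conjecture 10 of BPP assumes that $\E_\pi(fv_n)$ converges. This implies
(\ref{KV}), by monotone convergence along even $n$, so Theorem \ref{T2} proves
that conjecture. The version in continuous time follows.

\begin{corollary}
\label{C2}Let $(\xi_t)_{t\ge0}$ be a right continuous Markov process on a
Polish space, reversible and ergodic with respect to $\pi$, with generator $L$
on $\LL_2(\pi)$. Let $V\in\LL_2^0(\pi)$ have spectral measure $\nu$ with respect
to $-L$, and assume $\sigma^2=2\int s^{-1}\nu(ds)<\infty$. Then, for
$\pi$-almost every $x$,
\[
n^{-1/2}\int_0^{nt}V(\xi_s)\,ds\Rightarrow\sigma W(t)\quad\text{under }\PP^x.
\]
\end{corollary}

Our last application is to random media. Attach to the nearest neighbor edges
of $\mathbb Z^d$ conductances $\omega_{zz'}=\omega_{z'z}\in(0,\infty)$, whose law
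$\mathbf P$ is stationary and ergodic under the translations
$(\tau_z)_{z\in\mathbb Z^d}$. Put $c_\omega(z)=\sum_{z'}\omega_{zz'}$. Given
$\omega$, the walk $(Z_n)$ starts at $0$ and moves from $z$ to a neighbor $z'$
with probability $\omega_{zz'}/c_\omega(z)$. The variable speed walk is the
continuous time walk with jump rates $\omega_{zz'}$.

\begin{corollary}
\label{C3}Let $d\ge1$ and assume $\mathbf E\,\omega_{0e}<\infty$ for every
neighbor $e$ of $0$. Then, for $\mathbf P$-almost every $\omega$,
$n^{-1/2}Z_{[nt]}$ converges weakly to a Brownian motion with a deterministic
covariance matrix $\Sigma$. If also $\mathbf E(1/\omega_{0e})<\infty$ for every
$e$, then $\Sigma$ is nonsingular. The same assertions hold for the variable
speed walk.
\end{corollary}

The averaged statement is due to De Masi et al. (1989). Biskup (2011) proved
the quenched one under these two moment conditions for $d\le2$. For $d\ge3$,
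Bella and Sch\"affner (2020), improving on Andres, Deuschel and Slowik (2015),
required $\omega_{0e}\in\LL_p$ and $1/\omega_{0e}\in\LL_q$ with
$1/p+1/q<2/(d-1)$. First moments were expected to be the optimal condition; see
the survey by Andres (2025). Moments of order less than one do not suffice
(Barlow, Burdzy and Tim\'ar, 2016).

One question is left open. Under their stronger assumption, Cuny and Peligrad
also showed that $\E^x(S_n-M_n)^2=o(n)$ almost surely. We do not know whether
this, or (\ref{A2}), holds under (\ref{KV}) alone.

\section{Preliminary considerations}

Since $\PP=\int\PP^x\pi(dx)$, an event of $\PP$-probability one has
$\PP^x$-probability one for almost every $x$, and a $\PP$-integrable variable is
$\PP^x$-integrable for almost every $x$. We apply this only to countably many
objects, and do so without comment.

Let $A_n=n^{-1}(I+Q+\dots+Q^{n-1})$. Hopf's ergodic theorem (see Krengel, 1985)
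states that, for $g\in\LL_1(\pi)$,
\begin{equation}
A_ng\to\E_\pi g\quad\pi\text{-a.s. and in }\LL_1(\pi). \label{Hopf}
\end{equation}
We have $\max_{k\le n}g^2(\xi_k)\le a^2+\sum_{k\le n}(g^2\one_{|g|>a})(\xi_k)$.
Using (\ref{Hopf}) and then letting $a\to\infty$, we get
\begin{equation}
\frac1n\E^x\max_{0\le k\le n}g^2(\xi_k)\to0\quad\pi\text{-a.s., for }
g\in\LL_2(\pi). \label{max}
\end{equation}
In particular, in (\ref{A2}) and (\ref{A1}) we may replace $S_k$ by
\[
S_k'=S_k'(f)=\sum_{i=0}^{k-1}f(\xi_i)=S_k+f(\xi_0)-f(\xi_k).
\]

Let $\mu(dx,dy)=\pi(dx)Q(x,dy)$. The symbols $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$ refer to $\LL_2(\pi)$, $\LL_2(\mu)$ or $\LL_2(\PP)$,
according to the argument. For functions $h$ on $S$ and $G$ on $S\times S$ put
\[
\nabla h(x,y)=h(x)-h(y),\qquad \dv G(x)=\int G(x,y)Q(x,dy),
\]
and $\Gamma(h)=\dv((\nabla h)^2)$. Note that $\|\dv G\|\le\|G\|$.

Suppose that $h$ is finite and measurable, not necessarily integrable, and that
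$\nabla h\in\LL_2(\mu)$. Then $Q|h|<\infty$ almost surely and
$(I-Q)h=\dv\nabla h\in\LL_2(\pi)$. The function $D_h(x,y)=h(y)-Qh(x)$ satisfies
$\dv D_h=0$ and $\dv(D_h^2)\le\Gamma(h)$, and we have the decomposition of
Gordin (1969):
\begin{equation}
S_k'((I-Q)h)=M_k(D_h)+h(\xi_0)-h(\xi_k). \label{Gordin}
\end{equation}
A stationary martingale is a square integrable martingale under $\PP^x$ for
almost every $x$, so Doob's inequality gives
\begin{equation}
\E^x\max_{k\le n}M_k(D)^2\le4nA_n(\dv(D^2))(x). \label{Doob}
\end{equation}

The quenched limit theorem for martingales is well known (see Derriennic and
Lin, 2001). For the applications we allow the chain to carry \emph{marks}.
These are random vectors $Y_1,Y_2,\dots$ such that the conditional law of
$(\xi_{k+1},Y_{k+1})$, given all states and marks up to time $k$, is a fixed
kernel evaluated at $\xi_k$.

\begin{lemma}
\label{Lmart}Let $D_k=D(\xi_{k-1},\xi_k,Y_k)$ take values in $\mathbb R^d$, with
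$\E|D_1|^2<\infty$ and $\E(D_1|\xi_0)=0$. For almost every $x$, under $\PP^x$,
the process $n^{-1/2}\sum_{k\le nt}D_k$, $t\ge0$, converges weakly to a Brownian
motion with covariance matrix $\E(D_1D_1^{T})$.
\end{lemma}

\textbf{Proof.} The conditional expectations of $D_kD_k^T$ and of
$|D_k|^2\one_{|D_k|>a}$ given the past are $\pi$-integrable functions of
$\xi_{k-1}$. By Birkhoff's theorem their averages converge $\PP^x$-a.s., for
almost every $x$ and all integers $a$, to $\E(D_1D_1^T)$ and
$\E(|D_1|^2\one_{|D_1|>a})$. Hence the conditional covariances converge and the
conditional Lindeberg condition holds. These are the hypotheses of the
martingale functional CLT (Jacod and Shiryaev, 2003, Theorem VIII.3.33).
$\square$

\bigskip

Thus either (\ref{A2}) or (\ref{A1}) implies (\ref{QF}) with $\sigma=\|D\|$.

In the rest of this section the chain is reversible, so that $\mu$ is
symmetric. We call $G$ \emph{antisymmetric} if $G(y,x)=-G(x,y)$ $\mu$-a.s. For
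such $G\in\LL_2(\mu)$ and for $u\in\LL_2(\pi)$,
\begin{equation}
\langle u,\dv G\rangle=\tfrac12\langle\nabla u,G\rangle. \label{parts}
\end{equation}
The next lemma is a form of the forward-backward martingale decomposition of
Lyons and Zheng (1988); see also Wu (1999).

\begin{lemma}
\label{LFB}Let $G\in\LL_2(\mu)$ be antisymmetric. Then, under $\PP$,
\[
\|S_n'(\dv G)\|\le2\sqrt n\,\|G\|,\qquad
\Big\|\max_{k\le n}\Big|\sum_{i=1}^kG(\xi_{i-1},\xi_i)\Big|\Big\|
\le4\sqrt n\,\|G\|.
\]
\end{lemma}

\textbf{Proof.} Let $g=\dv G$, $d_i=G(\xi_{i-1},\xi_i)-g(\xi_{i-1})$ and
$d_i^*=G(\xi_i,\xi_{i-1})-g(\xi_i)$. The $d_i$ are martingale differences with
$\|d_i\|\le\|G\|$. By reversibility, $(d_n^*,\dots,d_1^*)$ has the law of
$(d_1,\dots,d_n)$. Antisymmetry gives
\begin{align*}
2S_n'(g)&=g(\xi_0)-g(\xi_n)-\sum_{i=1}^n(d_i+d_i^*),\\
2\sum_{i=1}^kG(\xi_{i-1},\xi_i)&=g(\xi_0)-g(\xi_k)+\sum_{i=1}^k(d_i-d_i^*).
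\end{align*}
The first identity yields the first bound. In the second, consider the maxima
over $1\le k\le n$ of $|g(\xi_0)-g(\xi_k)|$, $|\sum_{i\le k}d_i|$ and
$|\sum_{i\le k}d_i^*|$. Their norms are at most $2$, $2$ and $3$ times
$\sqrt n\|G\|$, the last two by Doob's inequality. $\square$

\bigskip

Kipnis and Varadhan worked with the resolvent of $Q$. We shall need a resolvent
with a weight. Let $\DD=\{1,2,4,8,\dots\}$.

\begin{lemma}
\label{Lres}Let $F\in\LL_2(\mu)$ be antisymmetric, let $f=\dv F$, and let
$\rho\ge1$ be $\pi$-integrable. For each $n\ge1$ there is
$w_n\in\LL_2(\rho\,d\pi)$ such that
\begin{equation}
\frac{\rho w_n}n+(I-Q)w_n=f, \label{res}
\end{equation}
and
\begin{equation}
\sum_{n\in\DD}\frac1n\E_\pi(\rho w_n^2)\le\|F\|^2. \label{square}
\end{equation}
Moreover, $f$ is centered and satisfies (\ref{KV}).
\end{lemma}

\textbf{Proof.} Let $\mathcal H=\LL_2(\rho\,d\pi)\subset\LL_2(\pi)$ and
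$B=\rho^{-1}(I-Q)$. Since $\rho\ge1$, the operator $B$ is bounded on $\mathcal H$
and $f/\rho\in\mathcal H$. Since
$\langle u,Bu'\rangle_{\mathcal H}=\langle u,(I-Q)u'\rangle$, it is self-adjoint
and nonnegative. So $w_n=(n^{-1}+B)^{-1}(f/\rho)$ is well defined and solves
(\ref{res}). If $\nu$ is the spectral measure of $f/\rho$ for $B$, then
\[
J_n:=\langle w_n,f\rangle=\int\frac{\nu(ds)}{n^{-1}+s},\qquad
\frac1n\E_\pi(\rho w_n^2)=\int\frac{n^{-1}\nu(ds)}{(n^{-1}+s)^2}
\le2(J_{2n}-J_n).
\]
By (\ref{res}) and (\ref{parts}),
\[
\tfrac12\|\nabla w_n\|^2\le J_n=\tfrac12\langle\nabla w_n,F\rangle .
\]
Therefore $\|\nabla w_n\|\le\|F\|$ and $0\le J_n\le\|F\|^2/2$, and
(\ref{square}) follows by telescoping. For the weight $\rho=1$ we have
$J_n=\int(n^{-1}+1-t)^{-1}\nu_f(dt)$, so (\ref{KV}) follows by monotone
convergence. Finally, (\ref{parts}) with $u=1$ gives $\E_\pi f=0$. $\square$

\section{Proofs}

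For Theorem \ref{T1} we shall solve the Poisson equation $(I-Q)h=f$ with a
function $h$ which may fail to be integrable, but for which $fh$ is integrable.
We first show that this makes the boundary terms in (\ref{Gordin}) negligible.

\begin{proposition}
\label{P1}Let $h$ be finite and measurable with $\nabla h\in\LL_2(\mu)$, and let
$f=(I-Q)h$. If $fh\in\LL_1(\pi)$, then
\begin{equation}
\frac1n\E^x\max_{0\le k\le n}h^2(\xi_k)\to0\quad\pi\text{-a.s.} \label{h1}
\end{equation}
and
\begin{equation}
\frac1n\E(h(\xi_n)-h(\xi_0))^2\to0. \label{h2}
\end{equation}
\end{proposition}

\textbf{Proof.} Put $H_k=h(\xi_k)$ and $d_k=D_h(\xi_{k-1},\xi_k)$, so that
$H_{k+1}-H_k=d_{k+1}-f(\xi_k)$. For almost every $x$ these increments lie in
$\LL_2(\PP^x)$. So do the $H_k$, because $H_0=h(x)$ is constant under $\PP^x$.

Fix a positive integer $a$ and let $\Phi(t)=((|t|-a)^+)^2$. The derivative
$\Phi'$ is $2$-Lipschitz, and
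$|\Phi'(t)|=2\Phi(t)^{1/2}\le2|t|\one_{|t|>a}$. As $\Phi$ vanishes on $[-a,a]$,
\[
\Phi(t)\le\Phi(s)+\Phi'(s)(t-s)+(t-s)^2\one_{|s|\vee|t|>a}.
\]
Define
\[
\kappa_a(x)=|f(x)h(x)|\one_{|h(x)|>a}
+\int(\nabla h(x,y))^2\one_{|h(x)|\vee|h(y)|>a}\,Q(x,dy).
\]
Let $\Phi^*=\max_{0\le k\le n}\Phi(H_k)$, and consider the $\PP^x$-martingale
$U_k=\sum_{i<k}\Phi'(H_i)d_{i+1}$. Summing the preceding inequality along the
path, we obtain
\[
\E^x\Phi^*\le\Phi(h(x))+\E^x\max_{k\le n}|U_k|+2nA_n\kappa_a(x).
\]
By the inequality of Davis (1970), the expected maximal modulus of a martingale
starting at $0$ is at most a universal constant $c_0$ times the expectation of
its square function. Hence
\begin{align*}
\E^x\max_{k\le n}|U_k|
&\le2c_0\,\E^x\Big[\Big(\Phi^*\sum_{i<n}d_{i+1}^2\one_{|H_i|>a}\Big)^{1/2}\Big]\\
&\le\tfrac12\E^x\Phi^*+2c_0^2\,nA_n\kappa_a(x),
\end{align*}
where we used $\dv(D_h^2)\one_{|h|>a}\le\kappa_a$. Since $\E^x\Phi^*$ is finite,
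\[
\E^x\Phi^*\le2\Phi(h(x))+4(1+c_0^2)\,nA_n\kappa_a(x).
\]
Now $\max_{k\le n}H_k^2\le2a^2+2\Phi^*$. By (\ref{Hopf}), the upper limit of the
left side of (\ref{h1}) is almost surely at most $8(1+c_0^2)\E_\pi\kappa_a$. This
tends to $0$ as $a\to\infty$, by dominated convergence, and (\ref{h1}) follows.

To prove (\ref{h2}), choose a smooth $\beta\ge0$ supported in $[-1/2,1/2]$ with
$\beta'(0)=2$. Let $\psi(t)=(t-1)^2+\beta(t)$ and $K=\sup|\psi''|\ge2$. Then
$\psi(1)=\psi'(0)=0$. Given $x$, write $b=h(x)$, and set $\Psi(t)=b^2\psi(t/b)$
if $b\ne0$ and $\Psi(t)=t^2$ if $b=0$. In both cases
\[
\Psi(b)=0,\qquad\Psi(t)\ge(t-b)^2,\qquad|\Psi''|\le K,\qquad|\Psi'(t)|\le K|t|.
\]
Taylor's formula gives
\begin{align*}
\E^x\Psi(H_{k+1})-\E^x\Psi(H_k)
&\le-\E^x\big(\Psi'(H_k)f(\xi_k)\big)+\tfrac K2\E^x(H_{k+1}-H_k)^2\\
&\le KQ^k(|fh|+\Gamma(h))(x).
\end{align*}
Consequently $n^{-1}\E^x(H_n-H_0)^2\le KA_n(|fh|+\Gamma(h))(x)$. The right side
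is uniformly integrable with respect to $\pi$, by (\ref{Hopf}). The left side
tends to $0$ almost surely, by (\ref{h1}). Integration in $x$ gives (\ref{h2}).
$\square$

\bigskip

\textbf{Proof of Theorem \ref{T1}.}

It suffices to find a stationary martingale satisfying (\ref{A2}) and
$\|S_n-M_n\|=o(\sqrt n)$. The functions having such a martingale form a vector
space. By (\ref{Gordin}) and (\ref{max}), this space contains $(I-Q)\varphi$.
When $f$ is replaced by $\tilde f$, the function $\theta_n$ changes by at most
$2\|\varphi\|$ in $\LL_2(\pi)$. So we may assume that $\varphi=0$, and also that
$f\ne0$.

We first bound $\nabla\theta_n$. The associated martingale differences are those
of Wu and Woodroofe (2004), which BPP also use. Expanding the square,
\[
\frac1n\E S_n^2=2\langle f,\theta_n\rangle-\|f\|^2\le2\E_\pi|f\theta_n|.
\]
For $1\le k\le n$ we have
$\E(S_n|\mathcal F_k)-\E(S_n|\mathcal F_{k-1})=D_{v_{n-k+1}}(\xi_{k-1},\xi_k)$.
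By convexity and orthogonality,
\[
\|D_{\theta_n}\|^2\le\frac1n\sum_{k=1}^n\|D_{v_k}\|^2\le\frac1n\E S_n^2.
\]
Also $\nabla\theta_n(x,y)=(f-f_n)(x)-D_{\theta_n}(x,y)$. Thus (\ref{C}) provides
integers $n_i\uparrow\infty$ along which both $\E_\pi|f\theta_n|$ and
$\|\nabla\theta_n\|$ are bounded. We may assume that $\nabla\theta_{n_i}$
converges weakly in $\LL_2(\mu)$ to some $F$. Since
$\dv\nabla\theta_n=f-f_n\to f$ in $\LL_2(\pi)$, by the mean ergodic theorem, we
have $\dv F=f$.

Next we show that $F$ is a gradient. This step is a weighted relative of the
theorem of Lin and Sine (1983) on coboundaries in $\LL_1$. By Mazur's lemma
there are finite convex combinations $u_l$ of the $\theta_{n_i}$ such that
$\nabla u_l\to F$ in $\LL_2(\mu)$. Passing to a subsequence, the convergence also
holds $\mu$-a.s. The sequence $(fu_l)$ is bounded in $\LL_1(\pi)$. By the theorem
of Koml\'os (1967), every bounded sequence in $\LL_1$ has a subsequence whose
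arithmetic means converge almost surely to a finite limit. Let $h_l$ be the
arithmetic means of the corresponding subsequence of $(u_l)$. Then $fh_l$
converges $\pi$-a.s., $\sup_l\E_\pi|fh_l|<\infty$, and $\nabla h_l\to F$
$\mu$-a.s.

Let $C$ be the set on which $h_l$ has a finite limit. Up to a null set it
contains $\{f\ne0\}$, so $\pi(C)>0$. Because $h_l(x)-h_l(y)$ has a finite limit
$\mu$-a.s., we have $\one_C(x)=\one_C(y)$ $\mu$-a.s. Hence $Q\one_C=\one_C$, and
$\pi(C)=1$ by ergodicity. The limit $h=\lim_lh_l$ satisfies $\nabla h=F$, so
$(I-Q)h=f$. Fatou's lemma gives $fh\in\LL_1(\pi)$.

By (\ref{Gordin}) and Proposition \ref{P1}, the martingale $M_n(D_h)$ has both
required properties. $\square$

\bigskip

\textbf{Proof of Corollary \ref{C1}.}

We always have $\E_\pi|\tilde f\theta_n|\le\sup_k\E_\pi|\tilde fv_k|$. For (a)
take $\varphi=0$. The two forms of (a) are equivalent because
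$\E(S_n|\mathcal F_0)=(v_{n+1}-f)(\xi_0)$. For (b) take $\varphi=\theta_m$ or
$\varphi=v_m$, which gives $\tilde f=f_m$ or $\tilde f=Q^mf$. In case (c), write
$f=(I-Q)u$ with $u\in\LL_q(\pi)$. Then $v_n=u-Q^nu$, so
$\E_\pi|fv_n|\le2\|f\|_p\|u\|_q$ and (a) holds. $\square$

\bigskip

Theorem \ref{T2} rests on the following maximal inequality.

\begin{proposition}
\label{P2}Let the chain be reversible, let $F\in\LL_2(\mu)$ be antisymmetric,
and let $f=\dv F$. Then
\[
\limsup_{n\to\infty}\frac1{\sqrt n}\E^x\max_{k\le n}|S_k'(f)|\le3\|F\|
\quad\pi\text{-a.s.}
\]
\end{proposition}

Like Cuny and Peligrad (2012), we exploit summability over dyadic times. Their
iterated logarithm is the cost of proving that the approximating martingale
differences converge almost surely. We avoid that step and bound only the time
average of their conditional variances. The error in this bound involves the
product of $F$ with the resolvent, and the weight $\rho$ is chosen to put this
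product in $\LL_2(\mu)$. The weight amounts to a change of clock. A change of
clock was used, together with a weighted Sobolev inequality, by Ba and Mathieu
(2015) for diffusions in a periodic potential.

\bigskip

\textbf{Proof.} Put
\[
\gamma=\dv(F^2),\qquad\rho=1+\gamma,
\]
so that $\E_\pi\gamma=\|F\|^2$. Take $w_n$ from Lemma \ref{Lres} and let
$\eta_n=n^{-1}\E_\pi(\rho w_n^2)$. Until the last lines of the proof, $n$ tends
to infinity in $\DD$. By (\ref{square}), $\sum_{n\in\DD}\eta_n<\infty$.
Therefore
\begin{equation}
u_n\ge0\text{ and }\E_\pi u_n=O(\eta_n)\quad\text{imply}\quad
u_n\to0\ \ \pi\text{-a.s.} \label{BC}
\end{equation}
By (\ref{res}) and (\ref{Gordin}),
\begin{equation}
S_k'(f)=\frac1n\sum_{i<k}(\rho w_n)(\xi_i)+\big(w_n(\xi_0)-w_n(\xi_k)\big)
+M_k(D_{w_n}). \label{dec}
\end{equation}
We estimate the three terms in turn.

\medskip

\emph{The drift term.} By the Cauchy--Schwarz inequality,
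\[
\frac1{\sqrt n}\E^x\Big(\frac1n\sum_{i<n}(\rho|w_n|)(\xi_i)\Big)
\le\big(A_n\rho(x)\big)^{1/2}\Big(\frac1nA_n(\rho w_n^2)(x)\Big)^{1/2}.
\]
The first factor converges by (\ref{Hopf}). The square of the second has
integral $\eta_n$. By (\ref{BC}), the product tends to $0$ almost surely.

\medskip

\emph{The boundary term.} Fix a rational $\varepsilon>0$ and let
\[
z_n=\operatorname{sign}(w_n)\,(|w_n|-\varepsilon\sqrt n)^+.
\]
This is a nondecreasing $1$-Lipschitz function of $w_n$, so
$(\nabla z_n)^2\le\nabla z_n\nabla w_n$. Also $z_nw_n\ge0$. From (\ref{parts})
and (\ref{res}) we obtain
\[
\|\nabla z_n\|^2\le2\langle z_n,(I-Q)w_n\rangle\le2\langle z_n,f\rangle
=\langle\nabla z_n,F\rangle.
\]
The function $\nabla z_n(x,y)$ vanishes unless $|w_n(x)|$ or $|w_n(y)|$ exceeds
$\varepsilon\sqrt n$. By the Cauchy--Schwarz inequality and the symmetry of the
measure $F^2d\mu$,
\[
\|\nabla z_n\|^2\le2\E_\pi\big(\gamma\one_{|w_n|>\varepsilon\sqrt n}\big)
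\le2\varepsilon^{-2}\eta_n.
\]
The second bound of Lemma \ref{LFB}, with $G=\nabla z_n$, now gives
\[
\frac1n\E\max_{0\le k\le n}z_n^2(\xi_k)\le\frac2n\|z_n\|^2+32\|\nabla z_n\|^2
\le(2+64\varepsilon^{-2})\eta_n.
\]
By (\ref{BC}), $n^{-1}\E^x\max_{0\le k\le n}z_n^2(\xi_k)\to0$ almost surely. Since
$|w_n|\le\varepsilon\sqrt n+|z_n|$ and $\varepsilon$ is arbitrary,
\[
\frac1{\sqrt n}\E^x\max_{0\le k\le n}|w_n(\xi_k)|\to0\quad\pi\text{-a.s.}
\]

\medskip

\emph{The martingale term.} Define
\[
G_n(x,y)=(w_n(x)+w_n(y))F(x,y).
\]
This function is antisymmetric and, by the choice of $\rho$,
\begin{equation}
\|G_n\|^2\le4\E_\pi(\gamma w_n^2)\le4n\eta_n. \label{G}
\end{equation}
Expanding the square and using (\ref{res}), we have almost surely
\[
\Gamma(w_n)=(Q-I)(w_n^2)+2w_n(I-Q)w_n\le(Q-I)(w_n^2)+2w_nf.
\]
At each point $(x,y)$,
\[
2w_n(x)F=G_n+F\,\nabla w_n\le G_n+\tfrac12F^2+\tfrac12(\nabla w_n)^2.
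\]
Integration against $Q(x,dy)$ yields
$2w_nf\le\dv G_n+\gamma/2+\Gamma(w_n)/2$. Combining these bounds, we get the
pointwise inequality
\[
\Gamma(w_n)\le\gamma+2\dv G_n+2(Q-I)(w_n^2),
\]
in which all the functions are integrable. Apply the positive operator $A_n$.
The last term telescopes, and
\begin{equation}
A_n\Gamma(w_n)\le A_n\gamma+2A_n(\dv G_n)+\frac2nQ^n(w_n^2). \label{energy}
\end{equation}
By Jensen's inequality, the first bound of Lemma \ref{LFB} and (\ref{G}),
\[
\|A_n(\dv G_n)\|^2\le\frac1{n^2}\|S_n'(\dv G_n)\|^2\le\frac4n\|G_n\|^2
\le16\eta_n.
\]
Moreover $n^{-1}\E_\pi Q^n(w_n^2)\le\eta_n$. By (\ref{BC}), the last two terms of
(\ref{energy}) tend to $0$ almost surely, while $A_n\gamma\to\|F\|^2$ by
(\ref{Hopf}). Inequality (\ref{Doob}) then gives
\[
\limsup_{n\in\DD}\frac1n\E^x\max_{k\le n}M_k(D_{w_n})^2\le4\|F\|^2
\quad\pi\text{-a.s.}
\]

\medskip

Inserting the three estimates in (\ref{dec}) proves the assertion along $\DD$,
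with the constant $2$. For general $n$, bound the maximum over $k\le n$ by the
maximum over $k\le n'$, where $n'\in\DD$ and $n\le n'<2n$. This gives the
constant $2\sqrt2<3$. $\square$

\bigskip

\textbf{Proof of Theorem \ref{T2}.}

Let $p_m(t)=(t+\dots+t^m)/m$. Then $|p_m|\le1$ and $p_m\to0$ on $[-1,1)$. By
(\ref{parts}) and the spectral theorem,
\[
\|\nabla\theta_m-\nabla\theta_l\|^2=2\int\frac{(p_m-p_l)^2}{1-t}\,d\nu_f,\qquad
\|\nabla\theta_m\|^2=2\int\frac{(1-p_m)^2}{1-t}\,d\nu_f.
\]
By (\ref{KV}) and dominated convergence, $\nabla\theta_m$ converges in
$\LL_2(\mu)$ to an antisymmetric $F$, with $\dv F=f$ and
$\|F\|^2=2\int(1-t)^{-1}d\nu_f$. Set
\begin{equation}
D(x,y)=f(x)-F(x,y). \label{D}
\end{equation}
Then $\dv D=0$ and $\|D\|^2=\|F\|^2-\|f\|^2=\int\frac{1+t}{1-t}\,d\nu_f$.

As in BPP, we fix $m$ and let it grow afterwards. The function
$F_m=F-\nabla\theta_m$ is antisymmetric and $\dv F_m=f_m$. Furthermore
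$(D-D_{\theta_m})(x,y)=f_m(x)-F_m(x,y)$, which has norm at most $\|F_m\|$. Since
$f=(I-Q)\theta_m+f_m$, identity (\ref{Gordin}) gives
\[
S_k'(f)-M_k(D)=S_k'(f_m)-M_k(D-D_{\theta_m})+\theta_m(\xi_0)-\theta_m(\xi_k).
\]
Apply Proposition \ref{P2} to the first term, (\ref{Doob}) and (\ref{Hopf}) to
the second, and (\ref{max}) to the remaining two. For almost every $x$ and all
$m$ we obtain
\[
\limsup_{n\to\infty}\frac1{\sqrt n}\E^x\max_{k\le n}|S_k'(f)-M_k(D)|\le5\|F_m\|.
\]
Letting $m\to\infty$ proves (\ref{A1}). Lemma \ref{Lmart} completes the proof.
$\square$

\bigskip

\textbf{Proof of Corollaries \ref{C2} and \ref{C3}.}

Consider a reversible ergodic chain with square integrable marks $Y_k$. Suppose
that each coordinate of $f(x)=\E^xY_1$ is centered and satisfies (\ref{KV}).
Define $D$ coordinatewise by (\ref{D}). Then
\[
\sum_{i=1}^kY_i=\sum_{i=1}^k\widehat D_i+\big(S_k'(f)-M_k(D)\big),\qquad
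\widehat D_i=Y_i-f(\xi_{i-1})+D(\xi_{i-1},\xi_i).
\]
By Theorem \ref{T2} and Lemma \ref{Lmart}, for almost every $x$ the process
$n^{-1/2}\sum_{i\le nt}Y_i$ converges under $\PP^x$ to a Brownian motion with
covariance $\Sigma=\E(\widehat D_1\widehat D_1^T)$.

For Corollary \ref{C2}, take $Q=e^L$ and $Y_k=\int_{k-1}^kV(\xi_s)ds$. This chain
is ergodic, since $e^Lg=g$ implies $Lg=0$ by the spectral theorem. Here
$f=\int_0^1e^{sL}V\,ds$, and the integral in (\ref{KV}) equals
$\int s^{-2}(1-e^{-s})\nu(ds)\le\sigma^2/2$. Noninteger times contribute at most
$n^{-1/2}\max_{k\le nt+1}\int_{k-1}^k|V(\xi_s)|ds$. This tends to $0$ almost
surely, by stationarity, square integrability and the Borel--Cantelli lemma. The
limit law does not depend on $x$, so it is also the limit under $\PP$. Kipnis
and Varadhan (1986) identified the variance of that limit as
$2\int s^{-1}\nu(ds)$.

For Corollary \ref{C3} we use the environment seen from the walk, as in De Masi
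et al. (1989). Put $\bar c=\mathbf Ec_\omega(0)$ and
\[
\xi_k=\tau_{Z_k}\omega,\qquad Y_k=Z_k-Z_{k-1},\qquad
\pi(d\omega)=\bar c^{\,-1}c_\omega(0)\mathbf P(d\omega).
\]
The measures $\pi$ and $\mathbf P$ are equivalent. For nonnegative measurable
$\Theta$, translation invariance gives
\[
\sum_{|e|=1}\mathbf E\big(\omega_{0e}\Theta(\omega,\tau_e\omega,e)\big)
=\sum_{|e|=1}\mathbf E\big(\omega_{0e}\Theta(\tau_e\omega,\omega,-e)\big).
\]
So $(\xi_0,\xi_1,Y_1)$ and $(\xi_1,\xi_0,-Y_1)$ have the same law when $\xi_0$ has
law $\pi$. In particular the chain is stationary and reversible. It is ergodic:
if $g$ is bounded and $Qg=g$, then $\nabla g=0$ by (\ref{parts}), so $g$ is
translation invariant. The conditional expectation $\E(Y_1|\xi_0,\xi_1)$ is a
bounded antisymmetric function of $(\xi_0,\xi_1)$ whose divergence is $f$. By
Lemma \ref{Lres}, the coordinates of $f$ are centered and satisfy (\ref{KV}).
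This proves the convergence.

Nondegeneracy follows by the classical argument. For $u\in\mathbb R^d$ and
bounded $g$ we have $u\cdot e=\mathbf E(u\cdot e-g+g\circ\tau_e)$. The
Cauchy--Schwarz inequality then yields
\begin{align*}
\E\big(u\cdot Y_1-\nabla g(\xi_0,\xi_1)\big)^2
&=\frac1{\bar c}\sum_{|e|=1}
\mathbf E\big(\omega_{0e}(u\cdot e-g+g\circ\tau_e)^2\big)\\
&\ge\frac1{\bar c}\sum_{|e|=1}\frac{(u\cdot e)^2}{\mathbf E(1/\omega_{0e})}.
\end{align*}
By (\ref{D}) and the density of bounded functions in $\LL_2(\pi)$, the variable
$u\cdot\widehat D_1$ is an $\LL_2$ limit of variables
$u\cdot Y_1-\nabla g(\xi_0,\xi_1)$. Hence $u^T\Sigma u>0$ for $u\ne0$.

Finally, the variable speed walk follows the path $(Z_k)$ and makes its $n$-th
jump at time $\sum_{k<n}E_k/c_{\xi_k}(0)$, where the $E_k$ are independent
standard exponential variables, independent of the chain. By Birkhoff's theorem
this time is almost surely asymptotic to $n/\bar c$. A random change of time
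(Billingsley, 1999, Section 14) gives the result, with covariance
$\bar c\,\Sigma$. $\square$

\bigskip

\textbf{Proof of Remark \ref{R}.}

We add to a martingale a coboundary with rare high peaks. This is a familiar
source of counterexamples; compare Voln\'y and Woodroofe (2014) and Giraudo
(2015).

Choose integers $\ell_1\ge8$ and $\ell_{j+1}\ge2\ell_j$. Let $r_j=j^2$ for (i) and
$r_j=j$ for (ii), and choose primes $N_j\in[r_j\ell_j^2,2r_j\ell_j^2]$. These
primes are distinct, so the rotation $Ty=y+(1,1,\dots)$ of
$\prod_j\mathbb Z/N_j\mathbb Z$ is ergodic for the Haar measure $\lambda$. Writing
$|y_j|$ for the distance from $y_j$ to $0$, set
\[
h_j(y)=(\ell_j-|y_j|)^+,\qquad h=\sup_jh_j.
\]
Then
\begin{equation}
\sum_j\lambda(h_j\ne0)\le\frac12,\qquad\int h_j\,d\lambda\le\frac1{r_j},\qquad
\int|h_j-h_j\circ T|\,d\lambda\le\frac2{\ell_j}. \label{tents}
\end{equation}
So $h$ is finite on an invariant set of full measure, and there
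$|h-h\circ T|\le1$. The function $h-h\circ T$ is centered, because its ergodic
averages $(h-h\circ T^n)/n$ tend to $0$ in probability.

Let $(\zeta_n)$ be independent symmetric signs, independent of $y$. The chain
$\xi_n=(T^ny,\zeta_n)$ is stationary and ergodic. For
$f(y,\zeta)=\zeta+h(y)-h(Ty)$ we have $|f|\le2$ and
\begin{equation}
v_n=\zeta+h-h\circ T^n,\qquad S_n=\sum_{k=1}^n\zeta_k+h(Ty)-h(T^{n+1}y).
\label{ex}
\end{equation}

(i) Here $h$ is integrable and $f=(I-Q)(\zeta+h)$. Since $h$ is essentially
unbounded, ergodicity gives $\sup_nh\circ T^n=\infty$ almost surely. Thus
$g_f=\infty$ almost surely. Also $Qf\ne0$, so (\ref{BPP}) fails. The Ces\`aro
means of $\E_\pi|fQ^nf|$ tend to $\E_\pi|f|\int|h-h\circ T|d\lambda>0$, so $fv_n$
does not converge in $\LL_1(\pi)$.

Let $2\ell_j\le n<3\ell_j$. The event $|y_j|\le\ell_j/2$ has probability at least
$\ell_j/N_j$, and on it $h(y)\ge\ell_j/2$ and $h_j(T^ny)=0$. Independently, with
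probability at least $1/2$, $h_i(T^ny)=0$ for all $i\ne j$. Therefore
\[
\|\E(S_n|\mathcal F_0)\|^2=\int(h-h\circ T^n)^2d\lambda
\ge\frac{\ell_j^3}{8N_j}\ge\frac{\ell_j}{16j^2}.
\]
These values of $n$ contribute at least a constant times $1/j$ to the series in
(\ref{MW}), which therefore diverges.

(ii) Choose the $\ell_j$ so that in addition $a_{\ell_j}\ge j$. Then at most $a_n$
of them are less than or equal to $n$. By (\ref{tents}) and (\ref{ex}),
\[
\E_\pi|v_n|\le1+2\sum_j\min(1,n/\ell_j)\le5+2a_n,
\]
so $\E_\pi|fv_n|=O(a_n)$. Given $\varepsilon>0$, let $J=J(n)$ be the first index
with $\ell_J>\varepsilon\sqrt n$. Then
\[
\lambda\Big(\max_{0\le k\le n}h\circ T^k>\varepsilon\sqrt n\Big)
\le\sum_{j\ge J}\frac{n+2\ell_j}{N_j}
\le\frac2{J\varepsilon^2}+\frac4{\ell_J}\to0.
\]
By (\ref{ex}) and Donsker's theorem, the functional CLT holds under $\PP$ with
$\sigma=1$.

On the other hand, the events
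\[
\{y_j+k=0\bmod N_j\text{ for some integer }k\in(\ell_j^2,2\ell_j^2]\},\qquad j\ge1,
\]
are independent and have probabilities at least $1/(2j)$. Almost surely
infinitely many of them occur, and then $h(T^ky)\ge\sqrt{k/2}$ for infinitely
many $k$. When the chain starts at $(y,\zeta)$, the last two terms of $S_n$ in
(\ref{ex}) are deterministic. So $S_n/\sqrt n$ is an asymptotically standard
normal variable shifted by numbers which do not tend to $0$. It cannot converge
to a centered normal law. $\square$

\end{document}
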